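\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\partial}
\newcommand{\TT}{\mathbb T}
\newcommand{\RR}{\mathbb R}
\newcommand{\tb}{\langle t\rangle}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\bV}{\mathbf V}
\newcommand{\bS}{\mathbf S}
\newcommand{\bu}{\mathbf u}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fe}{\mathfrak e}
\newcommand{\sv}{\mathsf v}
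\newcommand{\sw}{\mathsf w}
\newcommand{\sm}{\mathsf m}
\newcommand{\sB}{\mathsf B}
\newcommand{\sH}{\mathsf H}
\newcommand{\sgn}{\operatorname{sgn}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[The threshold of 3d stratified Couette flow]{The Sobolev stability threshold of three-dimensional stratified Couette flow is $1/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the Sobolev stability threshold of stably stratified Couette flow in the $3d$ Boussinesq equations on $\TT\times\RR\times\TT$, for every Richardson number above $1/4$ and perturbations with zero horizontal mean. Perturbations of size $\nu^{1/2}|\log\nu|^{-4}$ keep their size for all time and obey the linear rates of inviscid damping and enhanced dissipation. Perturbations of size $\nu^\gamma$ with $\gamma<1/2$ can become arbitrarily large in a Sobolev norm. The previous upper bound for the exponent was $11/12$. The growth is caused by a mean current that internal waves leave behind as they disperse.
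\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

We consider the Boussinesq equations for a velocity $\mathbf v$ and a temperature $\mathcal T$,
\[
\de_t\mathbf v+\mathbf v\cdot\nabla\mathbf v+\nabla P=\nu\Delta\mathbf v+g_0\mathcal Te_2,\qquad
\de_t\mathcal T+\mathbf v\cdot\nabla\mathcal T=\nu\Delta\mathcal T,\qquad \nabla\cdot\mathbf v=0,
\]
with $(x,y,z)\in\TT\times\RR\times\TT$ and gravity along $y$. For $\alpha>0$, the pair $\mathbf v=ye_1$, $\mathcal T=1+\alpha y$ is a steady state, the stably stratified Couette flow. Put $\mathbf v=ye_1+u$, $\mathcal T=1+\alpha y-\sqrt{\alpha/g_0}\,\theta$ and $\beta=\sqrt{\alpha g_0}$. The perturbation $\psi=(u,\theta)$ solves
\begin{equation}\label{eq:main}
\begin{cases}
\de_tu+y\de_xu+u^2e_1+u\cdot\nabla u+\nabla p+\beta\theta e_2=\nu\Delta u,\qquad\nabla\cdot u=0,\\
\de_t\theta+y\de_x\theta-\beta u^2+u\cdot\nabla\theta=\nu\Delta\theta .
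\end{cases}
\end{equation}
The transition threshold problem asks how large $\psi(0)$ can be, in terms of $\nu$, if $\psi$ is to stay small. Coti Zelati, Del Zotto and Widmayer \cite{CDW} showed that the size $\nu^{11/12}$ is allowed when $\beta>\frac12$, so that stratification beats the exponent $1$ of homogeneous fluids. We find the exact exponent.

As in \cite{CDW}, $f_0$ is the mean of $f$ in $x$ (the zero mode) and $f_{\neq}=f-f_0$. The mean of $f_0$ in $z$ is $\overline f$ (the double zero mode), and $\widetilde f=f_0-\overline f$ (the simple zero mode). Regularity is measured in the frame that moves with the shear:
\[
\|f(t)\|_m:=\|f(t,x+ty,y,z)\|_{H^m}.
\]
For zero modes this is the usual $H^m$ norm.

\begin{theorem}[Stability below the threshold]\label{thm:stab}
Let $\beta>\frac12$ and $m\in\mathbb N$. There exist $s\in\mathbb N$ and $\nu_0,C>0$ with the following property. Let $0<\nu\le\nu_0$, and let $\psi(0)$ satisfy $\nabla\cdot u(0)=0$,
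\begin{equation}\label{eq:data}
\overline u^3(0)=\overline\theta(0)=0,\qquad \eps:=\|\psi(0)\|_{H^s}\le\nu^{\frac12}|\log\nu|^{-4}.
\end{equation}
Then \eqref{eq:main} has a unique global solution in $C_tH^s$. It satisfies
\begin{gather}
\|\psi_0\|_{L^\infty_tH^m}+\nu^{\frac12}\|\nabla\psi_0\|_{L^2_tH^m}\le C\eps,\label{eq:zero}\\
\|u^1_{\neq}\|_m+\|u^3_{\neq}\|_m+\tb^{\frac12}\|\theta_{\neq}\|_m+\tb^{\frac32}\|u^2_{\neq}\|_m\le C\eps\,e^{-\nu^{1/3}t},\qquad t\ge0.\label{eq:nonzero}
\end{gather}
\end{theorem}

\begin{theorem}[Growth above the threshold]\label{thm:growth}
Let $\beta>0$. There are constants $c,\kappa_*>0$ and a Schwartz datum $\psi_*$, independent of $x$ and with zero mean in $z$, such that the following holds. If
\[
\kappa:=\min\{\eps^2/\nu,\ 1/\eps\}\ge\kappa_*,
\]
then the solution with $\psi(0)=\eps\psi_*$ satisfies
\begin{equation}\label{eq:growth}
\sup_{t\ge0}\|\psi(t)\|_{H^6}\ge\kappa^c\eps .
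\end{equation}
If $\eps=\nu^\gamma$ with $0<\gamma<\frac12$, there is $m$ such that $\sup_t\|\psi(t)\|_{H^m}\to\infty$ as $\nu\to0$.
\end{theorem}

Call $\gamma$ \emph{admissible} if for every $m$ there is $s$ such that, for mean-free data with $\|\psi(0)\|_{H^s}\le\nu^\gamma$, the quantity $\sup_t\|\psi(t)\|_m$ tends to zero with $\nu$. For $\beta>\frac12$, the two theorems show that every $\gamma>\frac12$ is admissible and that no $\gamma<\frac12$ is.

\begin{remark}\leavevmode
\begin{itemize}
\item[$-$] The domain, the condition $\beta>\frac12$, the mean condition and the decay rates are those of \cite{CDW}. The mean condition limits the size of the current $\overline u^3$, which shears $u^1_0$ for a time $\nu^{-1}$. The need for such a condition was pointed out in \cite{CDW}.
\item[$-$] Unlike \cite{CDW}, we assume no $L^1$ localization. On the other hand we use many more derivatives, and we do not track $s$ or the dependence of the constants on $\beta$.
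\item[$-$] The argument of \cite{CDW} propagates an $O(\eps)$ bound on $\psi_0$ in $H^6$ or higher. By \eqref{eq:growth}, no such bound holds when $\eps\gg\nu^{1/2}$. A logarithmic window between the two theorems remains open.
\item[$-$] Theorem \ref{thm:growth} is about the creation of small scales. The $L^2$ norm of that solution stays $O(\eps)$, and we do not claim that it becomes turbulent. Stability in a weaker sense may persist for larger data.
\end{itemize}
\end{remark}

\subsubsection*{Context}
The threshold problem was put in its present form by Bedrossian, Germain and Masmoudi \cite{BGM}. For homogeneous $3d$ Couette flow the exponent $1$ was reached in Sobolev spaces in \cite{WZ,CWZ}, the obstruction being the lift-up effect. For $2d$ stratified Couette flow, stability at size $\nu^{1/3}$ is proved in \cite{Kn,RW}. Norm amplification was used to prove optimality of a $2d$ threshold in \cite{LMZ}.

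\smallskip\noindent\emph{Stratified and rotating flows in $3d$.}
Buoyancy removes the lift-up effect \cite{CD}. To our knowledge, the exponent $\frac{11}{12}$ of \cite{CDW}, or $\frac89$ when $\beta\gtrsim\nu^{-1/2}$, is the best in the literature for \eqref{eq:main} on our domain. On $\TT\times\RR^2$, where dispersion is stronger, Chen and Zhang \cite{CZ} obtain $\frac23+$, and $\frac34+$ with the rates in \eqref{eq:nonzero}. They ask whether these rates can be reached at $\frac23$ or below, and what the sharp threshold is. For rotating Couette flow, Li, Sun, Wang, Wei and Zhang \cite{LSWWZ} obtain $\frac56$ on $\TT\times\RR\times\TT$ and $\frac23+$ on $\TT\times\RR^2$. All of these works use dispersion through decay or Strichartz estimates, and none proves that its exponent is optimal.

\smallskip\noindent\emph{Internal waves and mean flows.}
The zero modes solve the $2d$ Boussinesq system near a stratified rest state. On $\RR^2$ its inviscid solutions persist for a time $\eps^{-2}$ \cite{JW}. On $\RR\times\TT$ the waves spread in one direction only, and they have resonant triads, which destabilize plane waves \cite{BMP,BFM}. The link between circulation on isotherms, pseudomomentum and wave-induced currents is classical in fluid mechanics \cite{AM,Bu}. We use it in both theorems.

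\subsubsection*{About the proofs}
The three kinds of modes are treated by different methods.
\begin{enumerate}
\item (Nonzero modes) Up to a time slightly beyond $\nu^{-1/3}$ we build an approximate solution of arbitrarily high order, in the spirit of \cite{Gr,CWZ}. It then suffices to prove one $L^2$ estimate for the linearization around it, with a polynomial loss in $\nu$. For this we flatten the zero-mode isotherms and pass to a good unknown of Alinhac type \cite{Al}. We then correct the energy of \cite{BCD,CD,CDW} by a normal form \cite{Sh}. The correction is bounded because it only involves waves of opposite frequency.
\item (Simple zero modes) We replace decay estimates by a bilinear space-time estimate in spaces of Bourgain type \cite{Bo,KPV}. It rests on the identity \eqref{eq:triad}, which shows that the three waves of a resonant triad never share one vertical group velocity. In the language of \cite{GMS}, the triad is never space-resonant in all its pairs at once.
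\item (Double zero modes) The circulation along an isotherm and the mean height of the isotherm solve heat equations with very small forcing. Hence $\overline u^3$ and $\overline\theta$ remain $O(\eps^2)$.
\item (Sharpness) This $O(\eps^2)$ current is really present. Once the waves have left, $\overline u^3$ equals their initial pseudomomentum. It shears $u^1_0$ by an amount $\eps^2t$ until $t\sim\nu^{-1}$.
\end{enumerate}

\subsection{Structure of the equations and choice of unknowns}
Let $\de_0=\de_t+y\de_x$ and $U=u+\beta^{-1}\theta e_1$. The variable $U^1_0$ already appears in \cite{CDW}. For $X=(U,\theta)$, the system \eqref{eq:main} becomes
\begin{equation}\label{eq:X}
(\de_0+u\cdot\nabla-\nu\Delta)X+(\nabla p+\beta\theta e_2,\,-\beta U^2)=0,\qquad\beta\,\nabla\cdot U=\de_x\theta .
\end{equation}
Let $\xi=(k,\eta,l)$ be the frequency in the original coordinates. On the Fourier side $\de_0$ acts as $\de_t-k\de_\eta$, which we denote by a dot. Put
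\[
\xi_h=(k,0,l),\quad h=|\xi_h|,\quad r=|\xi|,\quad n=\xi_h/h,\quad (h,\eta)=r(\cos\phi,\sin\phi),\quad|\phi|\le\tfrac\pi2,
\]
with $n=e_3$ if $h=0$. We use the orthonormal frame
\[
e_Q=e_2\times n,\qquad e_W=\cos\phi\,e_2-\sin\phi\,n,\qquad e_g=\xi/r,
\]
and write $\widehat U=Qe_Q+We_W+ge_g$ and $\Theta=\widehat\theta$. The component $Q$ is the linearized potential vorticity divided by $h$ (compare \cite{Yao}). We shall need the symbols
\[
\omega=\frac{\beta h}r,\qquad a=\frac{k\eta}{r^2},\qquad b=\frac{k\eta}{2\beta hr},\qquad\fg=\frac{|k|}r\qquad(b=0\text{ if }h=0).
\]
They satisfy
\begin{equation}\label{eq:symb}
\dot r=-ar,\quad\dot\phi=-\frac{kh}{r^2},\quad\dot e_W=\frac{kh}{r^2}e_g,\quad 2b\omega=a,\quad|b|\le\frac1{2\beta}<1,\quad|\dot b|\le\fg^2 .
\end{equation}
The constraint gives $g=k\Theta/(\beta r)$. The linear part of \eqref{eq:X} is therefore
\begin{equation}\label{eq:lin}
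\dot Q+\nu r^2Q=0,\qquad\dot W+\nu r^2W=-\omega\Theta+\frac{k^2h}{\beta r^3}\Theta,\qquad\dot\Theta+\nu r^2\Theta=\omega W+a\Theta .
\end{equation}

\subsection{Setup and overview of the proof of Theorem \ref{thm:stab}}
We may assume $m\ge100$. Put $j=m+6$, $L=|\log\nu|$ and
\[
T_1=NL\nu^{-\frac13},
\]
where the constant $N$ is fixed below. We always assume \eqref{eq:data}, and that $\nu$ is small in terms of all other parameters. Then
\begin{equation}\label{eq:small}
\eps\tb^{\frac32}+\eps\nu^{-\frac12}\le L^{-1},\qquad\eps\tb\le\nu^{\frac16},\qquad\tb\le\nu^{-\frac12}\qquad\text{for }t\le T_1 .
\end{equation}
The proof rests on four propositions.

\begin{proposition}[Approximate solution]\label{prop:A}
Let $M\ge3$. If $s$ is large enough, there is $\psi^a=(u^a,\theta^a)$ on $[0,T_1]$, with $\psi^a(0)=\psi(0)$, that solves \eqref{eq:main} with a pressure $p^a$ and a forcing $\mathcal R$. It satisfies
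\begin{gather*}
\|\mathcal R\|_{2j}\lesssim\eps\nu^{M/6},\qquad\|\psi^a_0\|_{2j}+\|\nabla p^a\|_{2j}\lesssim\eps,\\
\|(u^{a,1}_{\neq},u^{a,3}_{\neq})\|_{2j}+\tb^{\frac12}\|\theta^a_{\neq}\|_{2j}+\tb^{\frac32}\|u^{a,2}_{\neq}\|_{2j}\lesssim\eps e^{-5\nu^{1/3}t}.
\end{gather*}
\end{proposition}

\begin{proposition}[Linearization around $\psi^a$]\label{prop:B}
There is $C_0>0$, depending only on $\beta$, with the following property. Let $R$ solve the linearization of \eqref{eq:main} at $\psi^a$ on $[0,T]\subset[0,T_1]$, with forcing $F$ and $R(0)=0$. Then
\[
\sup_{[0,T]}\|R\|\le\nu^{-C_0}\sup_{[0,T]}\|F\| .
\]
\end{proposition}

\begin{proposition}[Late times]\label{prop:C}
Let $\psi$ solve \eqref{eq:main} on $[T_1,T]$, with $\|\psi_0\|_{H^{100}}\le\nu^{1/2}L^{-1}$ and $\|\nabla\psi_{\neq}\|_{L^\infty}\le\nu^{70}$. Then
\[
\|\psi_{\neq}(t)\|\le\nu^{-70}e^{-4\nu^{1/3}(t-T_1)}\|\psi_{\neq}(T_1)\| .
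\]
\end{proposition}

\begin{proposition}[Zero and double zero modes]\label{prop:D}
Let $s\ge m+7$. If \eqref{eq:nonzero} holds on $[0,T]$ with $m+6$ in place of $m$, then \eqref{eq:zero} holds on $[0,T]$, with a constant independent of $T$ and $\nu$.
\end{proposition}

We now fix $N=4(j+C_0+80)$, then $M\ge6(5N+C_0+1)$, and then $s\ge2j$ as required by Proposition \ref{prop:A}. Define $R=\psi-\psi^a$ for $t\le T_1$ and $R=\psi_{\neq}$ for $t>T_1$.

\begin{theorem}[Bootstrap step]\label{thm:boot}
Suppose that on $[0,T]$
\begin{equation}\label{eq:boot}
\|\nabla\psi\|_{L^\infty}\le1,\qquad\|\psi\|\le\eps/\nu,\qquad\|R\|\le\eps\nu^{N/2}e^{-4\nu^{1/3}t}.
\end{equation}
Then \eqref{eq:zero} and \eqref{eq:nonzero} hold on $[0,T]$, and so does \eqref{eq:boot} with its right-hand sides halved.
\end{theorem}

\begin{proof}
The standard energy estimate and interpolation give
\[
\frac d{dt}\|\psi\|_{H^{2j}}^2+\|\psi\|_{H^{2j}}^2\le C\|\psi\|_{H^{2j}}^2-2\nu\|\nabla\psi\|_{H^{2j}}^2\lesssim\nu^{-2j}\|\psi\|^2 .
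\]
Hence $\psi$ and $R$ are $O(\eps\nu^{-j-1})$ in $H^{2j}$. Interpolating with \eqref{eq:boot}, we obtain
\begin{equation}\label{eq:Rj}
\tb^2\|R\|_j\lesssim\tb^{j+2}\|R\|_{H^j}\lesssim\eps\nu^{\frac N4-j-2}e^{-\nu^{1/3}t}\le\eps\nu^{C_0+75}e^{-\nu^{1/3}t}.
\end{equation}
With Proposition \ref{prop:A}, this proves \eqref{eq:nonzero} with $j$ in place of $m$. Proposition \ref{prop:D} then gives \eqref{eq:zero}. These two bounds improve the first two inequalities in \eqref{eq:boot}.

For $t\le T_1$, apply Proposition \ref{prop:B} with $F=-\mathcal R-(u-u^a)\cdot\nabla R$. By \eqref{eq:Rj} the second term can be absorbed, and we get $\|R\|\le\eps\nu^{5N}\le\eps\nu^Ne^{-4\nu^{1/3}t}$. If $T\ge T_1$, it follows that $\|\psi_{\neq}(T_1)\|\lesssim\eps\nu^{5N}$. Proposition \ref{prop:C} then gives $\|R\|\lesssim\eps\nu^{N-70}e^{-4\nu^{1/3}t}$ for $t>T_1$.
\end{proof}

Theorem \ref{thm:stab} follows by local well-posedness and continuity. A solution can be continued as long as $\|\nabla\psi\|_{L^\infty}$ is bounded. The change in the definition of $R$ at $T_1$ is harmless, by the bound on $\psi_{\neq}(T_1)$.

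\subsection{Notation}
We write $\tb=1+t$, $\|\cdot\|$ for the $L^2$ norm and $\nabla_h=(\de_x,0,\de_z)$. Fourier integrals include the sums over discrete frequencies. Implicit constants may depend on $\beta,m,N,M$, but never on $\nu,\eps,t,T$.

With $\langle\xi\rangle_t=(1+k^2+(\eta+kt)^2+l^2)^{1/2}$ we have $\|f\|_m\simeq\|\langle\xi\rangle_t^m\widehat f\|$. For $m\ge2$ this is an algebra norm. The operators $\nabla_h$ and $\de_y+t\de_x$ cost one derivative in it, uniformly in $t$. Finally,
\begin{equation}\label{eq:damp}
\tb\lesssim r\langle\xi\rangle_t\qquad\text{if }k\ne0 .
\end{equation}

\section{Analysis of the nonzero modes}

\subsection{Preliminaries}\label{ssec:prelim}
For $k\ne0$ and a solution of \eqref{eq:lin}, consider
\[
E=\frac rh\big(|W|^2+|\Theta|^2+2b\Re W\overline\Theta\big).
\]
This is the functional of \cite{BCD,CD}. It is coercive because $\beta>\frac12$, which is the Miles--Howard condition. By \eqref{eq:symb} we have $\dot E+2\nu r^2E=O(\fg^2)E$. Along a characteristic, $\int\fg^2dt\le\pi$ and $\int_{t'}^tr^2\ge(t-t')^3/12$. Hence
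\begin{equation}\label{eq:orr}
|(W,\Theta)(t)|\lesssim\Big(\frac{r(t')}{r(t)}\Big)^{\frac12}e^{-\nu(t-t')^3/12}\,|(W,\Theta)(t')|,\qquad0\le t'\le t .
\end{equation}
By convexity $r(t')\le r(t)+r(0)$, and $r(0)\le\langle\xi\rangle_t$. So for every $\lambda$, the linear flow from $t'$ to $t$ maps $\|\cdot\|_{q+1}$ to $\|\cdot\|_q$ with norm at most $C_\lambda e^{-\lambda\nu^{1/3}(t-t')}$. Taking $t'=0$ and using \eqref{eq:damp}, we also get the rates $\tb^{-1/2}$ for $\theta_{\neq}$ and $\tb^{-3/2}$ for $u^2_{\neq}$. On zero modes, the linear flow of $X$ is a contraction in every $H^q$.

Call a multiplier on nonzero modes $O(t^{-1})$ if it is bounded by $C\langle\xi\rangle_t^C\tb^{-1}$. By \eqref{eq:damp}, the symbols $h/r$ and $e_W-\sgn(k)n$ are $O(t^{-1})$. Define $f=\mathsf PX_{\neq}$ by
\[
\widehat f=\big(Qe_Q+\sgn(k)Wn,\ \Theta\big).
\]
The pressure does not contribute to $f$, and \eqref{eq:X} gives
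\begin{equation}\label{eq:f}
\de_0f=(\mathsf L+\nu\Delta)f-\mathsf P(u\cdot\nabla X)_{\neq},
\end{equation}
where $\mathsf L=O(t^{-1})$ is read off from \eqref{eq:lin}. Up to $O(t^{-1})$, the multiplier $\mathsf P$ just deletes the second component. Also $X_{\neq}=f+O(t^{-1})f$, and in particular $u^2_{\neq}=O(t^{-1})f$.

\subsection{The approximate solution -- proof of Proposition \ref{prop:A}}
Let $\psi^{(1)}$ be the linear solution with data $\psi(0)$. For $n\ge2$, let $\psi^{(n)}$ solve the linear system with zero data and forcing $-\sum_{i+i'=n}u^{(i)}\cdot\nabla\psi^{(i')}$. In this subsection $\psi=\sum_n\psi^{(n)}$ is a formal series, and identities are read degree by degree.

We write $F\in\cO(d)$ if for all $n,q,\lambda$ there are $C$ and $s=s(n,q)$ such that
\[
\|F^{(n)}_0\|_q+e^{\lambda\nu^{1/3}t}\|F^{(n)}_{\neq}\|_q\le C\|\psi(0)\|_{H^s}^n\tb^{n+d},\qquad0\le t\le\nu^{-1}.
\]
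Then $\cO(d)\cO(d')\subset\cO(d+d')$, and $\nabla_h$ and $\de_y+t\de_x$ preserve $\cO(d)$. Multipliers that are $O(t^{-1})$ map $\cO(d)$ to $\cO(d-1)$. So does $\nu\Delta$, because $\nu\tb\lesssim1$ and $\nu\tb^3e^{-\nu^{1/3}t}\lesssim1$.

We claim that $\psi\in\cO(-1)$. In degree one this follows from Section \ref{ssec:prelim}. Let $n\ge2$ and assume the claim in lower degrees. Each term placed in $\cO(-2)$ below has a degree-$n$ part that involves lower degrees only.

Since $(u\cdot\nabla X)_0=\de_y(u^2X)_0+\de_z(u^3X)_0\in\cO(-2)$, Duhamel's formula gives the claim for $\psi^{(n)}_0$. For the nonzero modes, write
\[
u\cdot\nabla X=u\cdot\nabla_hX+u^2(\de_y+t\de_x)X-tu^2_{\neq}\de_xX-tu^2_0\de_xX .
\]
Only the last term fails to lie in $\cO(-2)$. So \eqref{eq:f} becomes
\[
\de_0f=(\mathsf L+\nu\Delta)f+tu^2_0\de_xf+\cO(-2).
\]
We remove the bad term by a shift in $x$. Let $\zeta=\theta_0/\beta$. Then $\de_t\zeta-u^2_0\in\cO(-2)$, so $tu_0^2-\de_t(t\zeta)\in\cO(-1)$. Put $f^\flat=e^{-t\zeta\de_x}f$, with the exponential expanded as a series. Since $\zeta$ does not depend on $x$,
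\[
\de_0f^\flat=e^{-t\zeta\de_x}(\mathsf L+\nu\Delta)e^{t\zeta\de_x}f^\flat+\cO(-2)=(\mathsf L+\nu\Delta)f^\flat+\cO(-2).
\]
The second equality holds because $t\zeta\in\cO(0)$ and $\mathsf L+\nu\Delta$ gains one power of $t$. Duhamel's formula bounds the degree-$n$ part of $f^\flat$ by $\int_0^t\langle t'\rangle^{n-2}dt'\lesssim\tb^{n-1}$, with the required exponential factor. The same bound follows for $f$ and $\psi_{\neq}$, and the claim is proved.

Let $\psi^a=\sum_{n\le M}\psi^{(n)}$. Then $\mathcal R=\sum_{i,i'\le M<i+i'}u^{(i)}\cdot\nabla\psi^{(i')}$ has size $\eps(\eps\tb)^M\le\eps\nu^{M/6}$. By \eqref{eq:small}, $\psi^a-\psi^{(1)}$ has size $\eps^2\tb\le\eps\tb^{-1/2}$, and the second component of its nonzero mode gains another factor $\tb^{-1}$. Finally, $\nabla p^a$ is a multiplier of order zero applied to $\psi^a$, $u^a\cdot\nabla u^a$ and $\mathcal R$. This proves the proposition. \qed

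\subsection{The linearized estimate -- proof of Proposition \ref{prop:B}}
Write $R=(v,\vartheta)$ and $\cD=\de_0+u^a\cdot\nabla-\nu\Delta$. The equations are
\[
\cD v+v^2e_1+v\cdot\nabla u^a+\nabla q+\beta\vartheta e_2=F^u,\qquad\cD\vartheta-\beta v^2+v\cdot\nabla\theta^a=F^\theta,\qquad\nabla\cdot v=0 .
\]
Taking the divergence gives $\Delta q=-\nabla\cdot(2v^2e_1+2v\cdot\nabla u^a+\beta\vartheta e_2-F^u)$. Hence $\|\nabla q\|\lesssim\|R\|+\|F\|$. We use \eqref{eq:small} throughout.

\subsubsection{Coordinates and good unknown}
For coefficients, $O(\cdot)$ refers to the norm $\|\cdot\|_{20}$. Put $\zeta=\theta^a_0/\beta$ and
\[
Y=y-\zeta,\qquad\bV=(u^{a,1}+\zeta)e_1+u^{a,3}e_3,\qquad\bS=e_1+\frac{\de_y\bV}{\de_yY},\qquad\rho=1-\beta^{-1}\de_y\theta^a .
\]
Proposition \ref{prop:A} gives
\begin{equation}\label{eq:coef}
\begin{gathered}
\rho-1=O(\eps\tb^{\frac12}),\qquad\bS=e_1+\de_yu^a+O(\eps)=e_1+O(\eps\tb),\\
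\cD Y,\ \nu\nabla\rho,\ \nu\nabla\bS=O(\eps\tb^{-1}),\qquad\cD\rho,\ \cD\bS=O(\eps).
\end{gathered}
\end{equation}
For $\cD Y$, the equation for $\theta^a_0$ shows that $\cD Y=u^{a,2}_{\neq}+O(\eps^2+\eps\nu^{1/2})$. For the last two bounds, use
\[
\cD\de_y\psi^a=\de_y\cD\psi^a-\de_x\psi^a-\de_yu^a\cdot\nabla\psi^a .
\]
Here $\de_yu^{a,2}=-\nabla_h\cdot u^a$ and $\nabla_h\de_yp^a$ are $O(\eps)$, and the quadratic term is $O(\eps^2\tb)$. So the first, third and fourth components of $\cD\de_y\psi^a$ are $O(\eps)$.

We pass to the coordinates $(x,Y,z)$, with gradient $\widetilde\nabla$. Their Jacobian matrix is $J=I+O(\eps)$, and $\cD J=O(\eps)$. Define
\[
\widetilde v=\frac{Jv}{\det J},\qquad\vartheta^*=\frac\vartheta\rho,\qquad U=\widetilde v+\beta^{-1}\vartheta^*\bS,\qquad X=(U,\vartheta^*).
\]
Then $\widetilde\nabla\cdot\widetilde v=0$, $\|X\|\simeq\|R\|$ and $\|\nabla R\|\lesssim\|\nabla X\|+\eps\tb^2\|X\|$. Let $\cE$ denote any term $\cE_0+\widetilde\nabla\cdot\cE_1$ with
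\[
\|\cE_0\|\lesssim\eps\|X\|+\eps\tb^{-1}\|\nabla X\|+\|F\|,\qquad\|\cE_1\|\lesssim\nu\eps\|\nabla X\| .
\]
The rule $\cD(ff')=f\cD f'+f'\cD f-2\nu\nabla f\cdot\nabla f'$, together with \eqref{eq:coef} and the bound on $\nabla q$, gives
\[
\cD\vartheta^*=\beta\widetilde v^2+\cE,\qquad\cD\widetilde v=-\widetilde v^2\bS-\widetilde\nabla q-\beta\rho\vartheta^*e_2+\cE .
\]
The large term $\widetilde v^2\bS$ therefore cancels in $\cD U$. In the new coordinates,
\[
\cD=\de_t+(Ye_1+\bV)\cdot\widetilde\nabla_h+(\cD Y)\de_Y-\nu JJ^T:\widetilde\nabla^2 .
\]
Dropping $(\cD Y)\de_Y$ and replacing $JJ^T$ by $I$ only produces terms $\cE$.

From now on we omit tildes and stars and write $y$ for $Y$. We have obtained
\begin{equation}\label{eq:model}
\begin{gathered}
(\de_0+\bV\cdot\nabla_h-\nu\Delta)X+(\nabla q+\beta\rho\vartheta e_2,\,-\beta U^2)=\cE,\\
\beta\,\nabla\cdot U=\de_x\vartheta+\nabla_h\cdot(\vartheta\,\de_y\bV).
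\end{gathered}
\end{equation}
In the moving frame, the change of coordinates differs from the identity by $O(\eps\tb)$, so it preserves the bounds on the coefficients. By \eqref{eq:coef}, in the new coordinates we have
\begin{equation}\label{eq:V}
\|\bV\|_{15}+\|\de_0\de_y\bV\|_{15}\lesssim\eps .
\end{equation}

\subsubsection{Weights and negligible terms}
Let $Q,W,g$ be the components of $\widehat U$. Let $\Theta=\widehat\vartheta$ and $\sigma=\widehat{\vartheta\,\de_y\bV}$. The constraint reads
\begin{equation}\label{eq:g}
g=\frac{k\Theta+\xi_h\cdot\sigma}{\beta r},\qquad\|\sigma\|\lesssim\eps\tb\|\Theta\| .
\end{equation}
Thus $\|X\|\simeq\|(Q,W,\Theta)\|$ and $\|\nabla X\|\lesssim\|r(Q,W,\Theta)\|+\|\Theta\|$. With $h_+=\max\{h,1\}$, define
\[
w=\Big(\frac{h_+}{|(h_+,\eta)|}+\frac1{\tb}\Big)^{-\frac12},\qquad\fm=e^{\kappa_0k\phi/h},\qquad G=\fm wW,\qquad\Gamma=\fm w\Theta .
\]
Here $\fm=1$ if $h=0$, and $\kappa_0$ is a large constant depending only on $\beta$. The factor $\fm\simeq1$ is a ghost weight, as in \cite{BGM}. We have
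\begin{equation}\label{eq:w}
1\lesssim w\le\tb^{\frac12},\qquad w^2h\le r,\qquad\frac{\dot w}w=-\frac a2+O(\tb^{-1}),\qquad\frac{\dot\fm}\fm=-\kappa_0\fg^2 .
\end{equation}
The third relation uses $|a|w^2\le1$. Put
\[
\sH^2=\tb^{-1}\|(Q,G,\Gamma)\|^2+\nu\|r(Q,G,\Gamma)\|^2+\|\fg(G,\Gamma)\|^2 .
\]
Call a term \emph{negligible} if it has the form $E_0+rE_1+\fg E_2$ with
\[
\tb^{\frac12}\|E_0\|+\nu^{-\frac12}\|E_1\|+\|E_2\|\lesssim L^{-1}\sH+\tb\|F\| .
\]
By \eqref{eq:small}, $\widehat\cE$ and $w\widehat\cE$ are negligible, with $E_2=0$.

We describe operators by their kernels in $(\xi,\xi')$. A prime denotes evaluation at $\xi'$. We write $\widehat\bV=\widehat\bV(\xi-\xi')$ and $\mu=\langle\xi-\xi'\rangle_t$, so that $|\xi_h-\xi_h'|\le\mu$ and $|\xi-\xi'|\lesssim\mu\tb$. By \eqref{eq:V}, $\|\mu^{10}\widehat\bV\|_{L^1}\lesssim\eps$. Young's inequality gives two rules.
\begin{itemize}
\item[(a)] A kernel $O(\mu^{10}|\widehat\bV|)$ applied to $\widehat X$ gives a term $\widehat\cE$.
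\item[(b)] A kernel $O\big(\mu^{10}|\widehat\bV|\,(\tb^{1/2}+\tb\fg+\tb\fg')\big)$ applied to $G$ or $\Gamma$ gives a negligible term.
\end{itemize}
By (a), we may replace the kernel of $\bV\cdot\nabla_h$ with the skew-adjoint kernel
\[
\sv=\tfrac i2\,\widehat\bV\cdot(\xi_h+\xi_h')\,\mathbf 1_{hh'\ne0},\qquad|\sv|\lesssim\mu|\widehat\bV|\min\{h,h'\}.
\]
Let $r_+$ and $r_-$ be the larger and the smaller of $r,r'$. When $hh'\ne0$,
\begin{equation}\label{eq:elem}
|n-n'|\lesssim\frac\mu{\max\{h,h'\}},\qquad|\phi-\phi'|\lesssim\frac{\mu\tb}{r_+},\qquad\frac w{w'}+\frac{w'}w\lesssim\min\Big\{\tb,\frac{\mu r_+}{r_-}\Big\}^{\frac12}.
\end{equation}
For $d\in\{\fm,b\}$, it follows that
\[
|d-d'|\lesssim\frac\mu{\max\{h,h'\}}+\min\Big\{\frac{|k|}h,\frac{|k'|}{h'}\Big\}\frac{\mu\tb}{r_+}.
\]
Therefore
\begin{equation}\label{eq:comm}
|\sv|\Big(\frac w{w'}+\frac{w'}w\Big)|d-d'|\lesssim\mu^3|\widehat\bV|\big(\tb^{\frac12}+\tb\fg+\tb\fg'\big),
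\end{equation}
which falls under (b).

\subsubsection{The equations for $Q,G,\Gamma$}
Since $|e_Q-e_Q'|=|n-n'|$, rule (a) gives
\begin{equation}\label{eq:Q}
\dot Q+\nu r^2Q=-\int\sv Q'\,d\xi'+\widehat\cE .
\end{equation}

Next we project \eqref{eq:model} on $e_W$. Let $c=\cos(\phi-\phi')=(hh'+\eta\eta')/(rr')$. Then
\[
e_W=c\,e_W'-\sin(\phi-\phi')e_g'+O(|n-n'|),\qquad|\sin(\phi-\phi')|\lesssim\frac{\mu\tb h'}{rr'}+\frac\mu r .
\]
Up to terms $\widehat\cE$, the equation for $W$ is the one in \eqref{eq:lin}, plus $-\int\sv cW'\,d\xi'$, plus three further terms. After multiplication by $w$, these three are negligible because $wh/r\le1$.
\begin{itemize}
\item The transport of $g$ has $L^2$ norm $\lesssim\eps\tb\|g\|\lesssim\eps\tb(\|\fg\Gamma\|+\eps\tb\|\Gamma\|)$.
\item The remaining part of $\dot e_W\cdot\widehat U$ is $O(\fg|\sigma|)$, by \eqref{eq:g}.
\item The term containing $\rho-1$ has $L^2$ norm $\lesssim\eps\tb^{1/2}\|\Gamma\|$.
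\end{itemize}

In the equation for $\Theta$, \eqref{eq:g} gives
\[
\beta\widehat U^2=\omega W+a\Theta+\int\frac{\eta(\eta-\eta')}{r^2}\,(i\widehat\bV\cdot\xi_h)\,\Theta'\,d\xi' .
\]
The integral vanishes if $h=0$. For $h\ge1$ we may replace $i\widehat\bV\cdot\xi_h$ by $\sv$. Indeed, they differ by $O(\mu|\widehat\bV|)$, and rule (b) applies because
\[
\frac{w|\eta-\eta'|}{w'r}\lesssim\mu\tb^{\frac12}.
\]
This bound is clear if $|\eta-\eta'|\le2r$. Otherwise $|\eta'|\ge\frac12|\eta-\eta'|$, so $w'^{-2}\lesssim\mu h/|\eta-\eta'|$, and it follows from $w^2\le r/h$.

Adding the transport term, the kernel acting on $\Theta'$ becomes
\[
-\sv\,\frac{h^2+\eta\eta'}{r^2}=-\sv c\,\frac{r'}r+O(\mu^2|\widehat\bV|).
\]
Let $K$ be the operator with kernel $\sv c\,w/w'$. The kernel of $K^*$ is $-\sv c\,w'/w$. The key cancellation is
\[
\frac{wr'}{w'r}-\frac{w'}w=ww'\Big(\frac{h'-h}r+\frac{r'-r}{r\tb}\Big)=O\Big(\frac{\mu ww'}r\Big).
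\]
After multiplication by $\sv$ this is $O(\mu^2|\widehat\bV|\tb^{1/2})$, which falls under (b). Finally, by \eqref{eq:comm}, the factor $\fm$ changes the kernels only by negligible terms. With $\mathcal N$ denoting negligible terms, we conclude that
\begin{equation}\label{eq:GG}
\begin{aligned}
\dot G+(\nu r^2+\kappa_0\fg^2)G&=-\tfrac a2G-\omega\Gamma-KG+O(\fg^2)\Gamma+O(\tb^{-1})G+\mathcal N,\\
\dot\Gamma+(\nu r^2+\kappa_0\fg^2)\Gamma&=\tfrac a2\Gamma+\omega G+K^*\Gamma+O(\tb^{-1})\Gamma+\mathcal N .
\end{aligned}
\end{equation}
The two kinds of $O(\cdot)$ multipliers here have absolute constants.

\subsubsection{The corrected energy}
The operator $K+K^*$ is not negligible. Its kernel is $\sv c\,ww'(h'/r'-h/r)$. With $\bar h=(h+h')/2$,
\[
\frac{h'}{r'}-\frac hr=\frac{\bar h(\eta-\eta')(\eta+\eta')}{rr'(r+r')}+O\Big(\frac\mu{r_-}\Big).
\]
The contribution of the last term falls under (b). Let $\sB$ be the self-adjoint operator with kernel $\widehat{\de_y\bV}(\xi-\xi')\cdot\mathbf b$, where
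\[
\mathbf b=\frac{\xi_h+\xi_h'}2\;c\;\frac{\eta+\eta'}{r+r'}\;\frac{\bar h\,ww'}{\beta(hr'+h'r)}\;\mathbf 1_{hh'\ne0}.
\]
Then $\omega\sB+\sB\omega=K+K^*$, up to a kernel of type (b).

Since $ww'\le(rr'/hh')^{1/2}$, we have $|\mathbf b|\lesssim\mu$. Now differentiate the factors of $\mathbf b$ along both characteristics. The bounded factors $c$ and $(\eta+\eta')/(r+r')$ have derivatives $O(\fg+\fg')$. The last fraction has logarithmic derivative $O(\fg+\fg'+\tb^{-1})$. Thus $|\dot{\mathbf b}|\lesssim\mu(\fg+\fg'+\tb^{-1})$, and by \eqref{eq:V} the kernel of $\dot\sB$ gives negligible terms. Moreover,
\begin{equation}\label{eq:B}
\|\sB\|_{L^2\to L^2}\lesssim\eps\tb,\qquad\|(\sB G,\sB\Gamma)\|+\nu^{\frac12}\|r(\sB G,\sB\Gamma)\|\lesssim L^{-1}\sH .
\end{equation}
By \eqref{eq:elem}, the kernels of $K$ and $K^*$ are $O(\mu^3|\widehat\bV|(r'+\tb))$. Hence $\|KG\|+\|K^*\Gamma\|\lesssim\sH$.

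Define
\[
\mathsf E=\|Q\|^2+\|G\|^2+\|\Gamma\|^2+2\Re\langle(b+\sB)G,\Gamma\rangle\simeq\|(Q,G,\Gamma)\|^2 .
\]
We differentiate $\mathsf E$ using \eqref{eq:Q} and \eqref{eq:GG}.
\begin{itemize}
\item The transport term in \eqref{eq:Q} is skew-adjoint and drops out.
\item The terms $a(|\Gamma|^2-|G|^2)$ cancel against $2b\omega(|G|^2-|\Gamma|^2)$.
\item The terms $\langle(K+K^*)\Gamma,\Gamma\rangle-\langle(K+K^*)G,G\rangle$ cancel, up to negligible terms, against those produced by $\omega$ in the derivative of $2\Re\langle\sB G,\Gamma\rangle$.
\item In the $b$ term, $K$ and $K^*$ produce $2\Re\langle[K,b]G,\Gamma\rangle$. This commutator is negligible by \eqref{eq:comm}.
\item The terms with $\dot b$ and $O(\fg^2)$ are absorbed by $\kappa_0\fg^2$, once $\kappa_0$ is large.
\item In the $\sB$ term, all other explicit terms of \eqref{eq:GG} contribute $O(L^{-1}\sH^2)$, by \eqref{eq:B}.
\item The negligible terms contribute $O(L^{-1}\sH^2+\tb\|F\|\sH)$.
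\end{itemize}
Altogether, with $c_\beta,C_\beta>0$ depending only on $\beta$,
\[
\frac d{dt}\mathsf E+c_\beta\sH^2\le C_\beta\tb^{-1}\mathsf E+CL^{-1}\sH^2+C\tb\|F\|\sH .
\]
For small $\nu$ we get $\frac d{dt}\mathsf E\le C_\beta\tb^{-1}\mathsf E+C\tb^2\|F\|^2$. Hence $\mathsf E\lesssim\tb^{C_\beta+3}\sup\|F\|^2$. Since $\|R\|^2\lesssim\mathsf E$ and $\tb\le\nu^{-1/2}$, the proposition follows. \qed

\subsection{Late times -- proof of Proposition \ref{prop:C}}
The zero modes do not change $k$, so a scalar weight is enough here. For $k\ne0$, let
\[
\fh=\frac{|k|}{|(k,\eta)|},\qquad\sw=\exp\Big(31\sgn(k)\int_0^\eta\frac{\mathbf 1_{|\eta'|\le1/\nu}}{|(k,\eta')|}\,d\eta'\Big).
\]
Then $\dot\sw/\sw=-31\fh\,\mathbf 1_{|\eta|\le1/\nu}$ and $\sup\sw/\inf\sw\le\nu^{-63}$. For fixed $k$,
\begin{equation}\label{eq:wcomm}
|\sw(\eta)/\sw(\eta')-1|\lesssim(1+|\eta-\eta'|)^{63}\,\fh(\eta).
\end{equation}
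Write $X$ for the nonzero mode of the unknown in \eqref{eq:X}, and estimate $\|\sw X\|^2$. The buoyancy terms cancel. By the constraint, the pressure contributes $\beta^{-1}\langle\sw p_{\neq},\sw\de_x\theta_{\neq}\rangle$, where
\[
\Delta p_{\neq}=-2\de_xu^2_{\neq}-\beta\de_y\theta_{\neq}-\nabla\cdot\big(2u_{\neq}\cdot\nabla u_0+(u_{\neq}\cdot\nabla u_{\neq})_{\neq}\big).
\]
The linear part of $p_{\neq}$ gives at most $5\|\fh^{1/2}\sw X\|^2$. The field $u_0$ is divergence free, so $u_0\cdot\nabla X$ contributes only a commutator. By \eqref{eq:wcomm}, it is bounded by
\[
C\nu^{\frac12}L^{-1}\|r\sw X\|\,\|\fh\sw X\| .
\]
All remaining terms, including the rest of the pressure, are bounded by
\[
C\big(\|\psi_0\|_{H^{100}}+\nu^{-63}\|\nabla\psi_{\neq}\|_{L^\infty}\big)\|\sw X\|^2\le\nu^{\frac13}\|\sw X\|^2 .
\]
Where $|\eta|>1/\nu$, viscosity dominates $31\fh$. Hence
\[
\frac12\frac d{dt}\|\sw X\|^2\le-\int\Big(25\fh+\frac{\nu r^2}2-\nu^{\frac13}\Big)|\sw\widehat X|^2\,d\xi\le-4\nu^{\frac13}\|\sw X\|^2 .
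\]
In the last step we used $\fh\ge\nu^{1/3}/5$ for $|\eta|\le4\nu^{-1/3}$. \qed

\section{Analysis of the zero and double zero modes}
From here on all functions depend on $(y,z)$ only. We drop the subscript $0$ and write $\xi=(\eta,l)$. Put
\[
\bu=(u^2,u^3),\quad\zeta=\theta/\beta,\quad V=u^1+\zeta,\quad\Psi=(\bu,\theta),\quad\cD=\de_t+\bu\cdot\nabla-\nu\Delta .
\]
Averaging \eqref{eq:X} in $x$ gives
\begin{equation}\label{eq:2d}
\cD\bu+\nabla p+\beta\theta e_2=(\cF^2,\cF^3),\qquad\cD\zeta-u^2=\cF^\zeta,\qquad\cD V=\cF^V,\qquad\nabla\cdot\bu=0 .
\end{equation}
Up to a constant factor in one component, $\cF=-\de_y(u^2_{\neq}X_{\neq})_0-\de_z(u^3_{\neq}X_{\neq})_0$. Under the hypothesis of Proposition \ref{prop:D}, and with $s_0=m+5$,
\begin{equation}\label{eq:F}
\|\cF\|_{H^{s_0}}\lesssim\eps^2e^{-\nu^{1/3}t},\qquad\|\overline\cF\|_{H^{s_0}}\lesssim\eps^2\tb^{-\frac32}.
\end{equation}

\subsection{Control of the double zero modes}
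Let $Y=y-\zeta$. If $\zeta$ is small, each isotherm $\{Y=c\}$ is a graph over $z$. Let $g^\sharp(c)$ be the mean in $z$ of $g/\de_yY$ along this graph. Define
\[
\cC=(u^3\de_yY-u^2\de_zY)^\sharp,\qquad Z=(\zeta\,\de_yY)^\sharp .
\]
Thus $2\pi\cC$ is the circulation of $\bu$ along the isotherm, and $Z$ is its mean displacement.

\begin{lemma}\label{lem:circ}
Let $q\ge1$, and let $\Psi$ solve \eqref{eq:2d} with $\|\Psi\|_{H^{q+3}}$ sufficiently small. Then
\begin{gather*}
\|\cC-\overline u^3\|_{H^q}+\|Z-\overline\zeta\|_{H^q}\lesssim\|\Psi\|_{H^{q+3}}^2,\\
\|(\de_t-\nu\de_c^2)(\cC,Z)\|_{H^q}\lesssim\nu\|\nabla\Psi\|_{H^{q+2}}^2+\|\overline\cF\|_{H^q}+\|\Psi\|_{H^{q+3}}\|\cF\|_{H^{q+1}} .
\end{gather*}
\end{lemma}

\begin{proof}
Standard composition estimates show that $g\mapsto g^\sharp$ is bounded on $H^q$ and $H^{q+1}$, and that
\[
\|g^\sharp-\overline g\|_{H^q}\lesssim\|\zeta\|_{H^{q+3}}\|g\|_{H^{q+1}} .
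\]
This gives the first bound.

Normalize $dz$ to have mass one, and let $F\in C_c^\infty(\RR)$. Then $\iint gF(Y)=\int g^\sharp F\,dc$. For the vorticity $\varpi=\de_yu^3-\de_zu^2$, integration by parts gives $\varpi^\sharp=\de_c\cC$. Also $1^\sharp=1+\de_cZ$. Since $\cD Y=-\cF^\zeta$,
\[
\frac d{dt}\iint gF(Y)=\iint(\cD g)F(Y)+\iint g\Big(\nu|\nabla Y|^2F''(Y)+(2\nu\Delta Y-\cF^\zeta)F'(Y)\Big).
\]
First take $g=\varpi$. We have $\cD\varpi=-\beta^2\de_zY+\de_y\cF^3-\de_z\cF^2$, and $\iint\de_zY\,F(Y)=0$. This yields
\[
(\de_t-\nu\de_c^2)\cC=\nu\de_c\big(\varpi(|\nabla Y|^2-1)\big)^\sharp+\big(\cF^3\de_yY-\cF^2\de_zY+\varpi\cF^\zeta-2\nu\varpi\Delta Y\big)^\sharp .
\]
Next take $g=1$, and use $|\nabla Y|^2=2\de_yY-1+|\nabla\zeta|^2$. This yields
\[
(\de_t-\nu\de_c^2)Z=-\nu\de_c(|\nabla\zeta|^2)^\sharp+(\cF^\zeta)^\sharp .
\]
In both cases the constant of integration in $c$ vanishes, because all terms lie in $L^2$. The second bound follows.
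\end{proof}

\subsection{Resonant triads}
Let $\mathbf e(\xi)=(l,-\eta)/|\xi|$. For $\sigma=\pm1$, put
\[
f^\sigma=\frac{\mathbf e\cdot\widehat\bu+i\sigma\widehat\theta}{\sqrt2},\qquad\Lambda^\sigma=\frac{\sigma\beta l}{|\xi|}.
\]
Then \eqref{eq:2d} gives
\begin{equation}\label{eq:wave}
(\de_t-i\Lambda^\sigma+\nu|\xi|^2)f^\sigma(\xi)=\sum_{\sigma_a,\sigma_b}\int_{\xi_a+\xi_b=\xi}\sm\,f^{\sigma_a}(\xi_a)f^{\sigma_b}(\xi_b)+\cF^\sigma,
\end{equation}
where, up to a constant,
\[
\sm=\big(\mathbf e(\xi_a)\cdot\xi\big)\big(\mathbf e(\xi)\cdot\mathbf e(\xi_b)+\sigma\sigma_b\big).
\]
Label the output $1$, the input of larger frequency $2$, and the other input $3$. Write $\mu=|\xi_3|$ and $\lambda=|\xi_2|$. Since $\mathbf e(\xi_a)\cdot\xi=\mathbf e(\xi_a)\cdot\xi_b$,
\begin{equation}\label{eq:null}
|\sm|\lesssim\min\{|\xi_1|,\lambda\},\qquad\text{and}\qquad|\sm|\lesssim\mu\ \text{ if }\sigma_1\ne\sigma_2 .
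\end{equation}
The second bound is immediate if $\xi_3=\xi_b$. If $\xi_3=\xi_a$, it follows from $|\mathbf e(\xi_1)-\mathbf e(\xi_2)|\le2\mu/|\xi_1|$. Let
\[
\Lambda_i=\Lambda^{\sigma_i}(\xi_i),\qquad v_i=\de_\eta\Lambda^{\sigma_i}(\xi_i),\qquad\Phi=\Lambda_1-\Lambda_2-\Lambda_3 .
\]

\begin{lemma}\label{lem:triad}
Suppose that $l_3\ne0$ and $|\xi_1|\ge1$. Then either $|\Phi|\gtrsim\mu^{-5}$, or
\begin{equation}\label{eq:transv}
|\sm|\lesssim\mu^2\qquad\text{and}\qquad\max_{i=1,2}|v_i-v_3|\gtrsim\mu^{-5}\lambda^{-1}.
\end{equation}
\end{lemma}

\begin{proof}
By scaling $\Lambda$ we may take $\beta=1$. Then $\eta_iv_i=\Lambda_i^3-\Lambda_i$. Since $\eta_1=\eta_2+\eta_3$ and $|\Lambda_i|\le1$,
\begin{equation}\label{eq:triad}
\eta_1(v_1-v_3)-\eta_2(v_2-v_3)=\Lambda_1^3-\Lambda_2^3-\Lambda_3^3-\Phi=3\Lambda_1\Lambda_2\Lambda_3+O(|\Phi|).
\end{equation}
So the lemma holds whenever $|\sm|\lesssim\mu^2$ and $|\Lambda_1\Lambda_2\Lambda_3|\gtrsim\mu^{-5}$. Note that $|\Lambda_3|\ge\mu^{-1}$.

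\emph{Case 1: $\lambda\ge16\mu^2$.} Then
\[
\Big|\frac{l_1}{|\xi_1|}-\frac{l_2}{|\xi_2|}\Big|\le\frac{2\mu}\lambda\le\frac{|\Lambda_3|}8 .
\]
If $\sigma_1=\sigma_2$, this gives $|\Phi|\ge\frac78|\Lambda_3|$. If $\sigma_1\ne\sigma_2$, then $|\sm|\lesssim\mu$. In that case $\Phi$ is within $|\Lambda_3|/8$ of both $2\Lambda_1-\Lambda_3$ and $-2\Lambda_2-\Lambda_3$. So either $|\Phi|\ge|\Lambda_3|/4$, or $|\Lambda_1|,|\Lambda_2|\ge|\Lambda_3|/4$ and \eqref{eq:triad} applies.

\emph{Case 2: $\lambda<16\mu^2$.} Then $|\sm|\lesssim\mu^2$. If $l_1l_2\ne0$, we have $|\Lambda_1\Lambda_2\Lambda_3|\gtrsim\mu^{-5}$, and \eqref{eq:triad} applies.

Otherwise $l_i=0$ for one index $i\in\{1,2\}$; let $i'$ be the other index. Then $\Lambda_i=v_i=0$, $|\eta_i|\ge1$ and $|l_{i'}|=|l_3|$. If $|\eta_3|\ge\frac14$, then $|v_i-v_3|=|v_3|\gtrsim\mu^{-3}$. If $|\eta_3|<\frac14$, then $|\eta_{i'}|\ge\frac34$, and $|\Phi|\ge|\Lambda_3|-|\Lambda_{i'}|\gtrsim\mu^{-2}$.
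\end{proof}

\subsection{A bilinear estimate}
Consider functions of $t\in\RR$ with frequencies in $\{|\xi|\ge1\}$. Let $\check f$ be the Fourier transform in space and time, and let
\[
\Omega=|\tau-\Lambda^\sigma(\xi)|+\nu|\xi|^2\ge\nu,\qquad\varrho=\Omega^{\frac12}+\Omega .
\]
Summing over $\sigma$, define
\[
\|f\|_{\cX}=\big\||\xi|^{s_0}\varrho\check f\big\|_{L^2_{\tau,\xi}},\qquad\|F\|_{\cY}=\big\||\xi|^{s_0}(1+\Omega^{-\frac12})\check F\big\|_{L^2_{\tau,\xi}} .
\]
If $(\de_t-i\Lambda+\nu|\xi|^2)f=F$, with $f$ and $F$ vanishing for very negative times, then $\|f\|_{\cX}\lesssim\|F\|_{\cY}$. Since $\int\varrho^{-2}d\tau\lesssim L$,
\begin{gather}
\|f\|_{L^\infty_tH^{s_0}}\lesssim\big\||\xi|^{s_0}\check f\big\|_{L^2_\xi L^1_\tau}\lesssim L^{\frac12}\|f\|_{\cX},\qquad\nu^{\frac12}\|f\|_{L^2_tH^{s_0+1}}\lesssim\|f\|_{\cX},\label{eq:Xfacts}\\
\|F\|_{\cY}\lesssim L^{\frac12}\|F\|_{L^1_tH^{s_0}}+\|F\|_{L^2_tH^{s_0}},\qquad\|F\|_{\cY}\lesssim\nu^{-\frac12}\|F\|_{L^2_tH^{s_0}} .\label{eq:Yfacts}
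\end{gather}
We also have, uniformly in $T$,
\begin{equation}\label{eq:cut}
\|\mathbf 1_{[0,T]}F\|_{\cY}\lesssim L\|F\|_{\cY}.
\end{equation}
To see this, fix $\xi$ and split the $\tau$ axis into $E_0=\{\Omega>1\}$ and the $O(L)$ nonempty sets $E_i=\{2^{-i}<\Omega\le2^{1-i}\}$. The weight is comparable to $2^{i/2}$ on $E_i$. The cutoff acts as a convolution of $L^2$ norm one, with kernel $O(|\tau|^{-1})$. For $|i-i'|\ge2$, its block from $E_{i'}$ to $E_i$ has Hilbert--Schmidt norm $O(2^{-|i-i'|/2})$. So every weighted block is bounded, and \eqref{eq:cut} follows.

Let $B(f,f)$ be the part of the quadratic term in \eqref{eq:wave} with $l_3\ne0$ and $|\xi_1|\ge1$. Both of its inputs lie in $\{|\xi|\ge1\}$.

\begin{proposition}\label{prop:bil}
We have $\|B(f,f)\|_{\cY}\lesssim L\nu^{-1/2}\|f\|_{\cX}^2$.
\end{proposition}

\begin{proof}
By \eqref{eq:null} and \eqref{eq:Xfacts},
\[
\|B(f,f)\|_{L^2_tH^{s_0}}\lesssim\|f\|_{L^2_tH^{s_0+1}}\|\check f\|_{L^1_{\tau,\xi}}\lesssim L^{\frac12}\nu^{-\frac12}\|f\|_{\cX}^2 .
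\]
This handles the region $\Omega_1\ge1$. By duality, it remains to prove that
\[
I=\int|\sm|\,\mu^{-s_0}\frac{F_1F_2F_3}{\varrho_1\varrho_2\varrho_3}\lesssim L\nu^{-\frac12}.
\]
Here the $F_i(\tau_i,\xi_i)\ge0$ have unit norm in $L^2$, and $(\tau_1,\xi_1)=(\tau_2,\xi_2)+(\tau_3,\xi_3)$. Recall that $|\xi_i|\le\nu^{-1/2}\varrho_i$. Let $c>0$ be small.

\emph{High modulation: $\Omega_i\ge c\mu^{-5}$ for some $i$.} Then $\varrho_i^{-1}\lesssim\mu^{5/2}$. Choose $i'\in\{1,2\}$ different from $i$. By \eqref{eq:null}, $|\sm|\lesssim\nu^{-1/2}\varrho_{i'}$. Let $i''$ be the remaining index. We put $F_{i''}/\varrho_{i''}$ in $L^2_\xi L^1_\tau$, at the cost of $L^{1/2}$. The factor $\mu^{5/2-s_0}$ is square integrable in $\xi_3$. Young's inequality then bounds this part of $I$ by $CL^{1/2}\nu^{-1/2}$.

\emph{Low modulation: $\Omega_i<c\mu^{-5}$ for all $i$.} Since $|\Phi|\le\Omega_1+\Omega_2+\Omega_3$, Lemma \ref{lem:triad} gives \eqref{eq:transv}. Consider the part where the maximum there is attained at $i$, and let $\{i,i'\}=\{1,2\}$. We have $\lambda\le2\mu|\xi_{i'}|$ and $|\xi_{i'}|\ge1$. Therefore
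\[
1\lesssim\mu^3|\xi_{i'}|^{\frac12}|v_i-v_3|^{\frac12}\le\mu^3\nu^{-\frac12}\varrho_{i'}|v_i-v_3|^{\frac12}.
\]
By Cauchy--Schwarz, this part of $I$ is at most a constant times
\[
\nu^{-\frac12}\sup_{\tau_{i'},\xi_{i'}}\Big(\sum_{l_3\ne0}|l_3|^{10-2s_0}\iint_{\Omega_i,\Omega_3\le1}\frac{|v_i-v_3|}{\Omega_i\Omega_3}\,d\tau_3\,d\eta_3\Big)^{\frac12}.
\]
Change variables from $(\tau_3,\eta_3)$ to $(\tau_i-\Lambda_i,\tau_3-\Lambda_3)$. The Jacobian is $|v_i-v_3|$. Almost every point has at most eight preimages. Indeed, for $d\ne0$, the equation $\Lambda_i\pm\Lambda_3=d$ implies a polynomial equation of degree at most eight in $\eta_3$, with leading coefficient $d^4$. So the double integral is at most
\[
8\Big(\int_{-1}^1\frac{d\tau}{|\tau|+\nu}\Big)^2\lesssim L^2 .
\]
The sum over $l_3$ converges because $s_0\ge6$.
\end{proof}

\subsection{Control of the zero modes -- proof of Proposition \ref{prop:D}}
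\subsubsection{The waves}
Let $f$ be the restriction of $(f^+,f^-)$ to $|\xi|\ge1$. For $T'\le T$, we extend $f|_{[0,T']}$ to all times as follows. It is zero for $t<-1$, it equals $(1+t)f(0)$ on $[-1,0]$, and it evolves linearly for $t>T'$.

Write $f=f^{\rm lin}+f^{\rm nl}$. Here $f^{\rm nl}$ is generated by the right-hand side of \eqref{eq:wave} on $[0,T']$, and $f^{\rm lin}$ is the linear solution for $t\ge0$. The forcing that generates $f^{\rm lin}$ is supported in $[-1,0]$ and is $O(\eps)$ in $H^{s_0}$. So $\|f^{\rm lin}\|_{\cX}\lesssim L^{1/2}\eps$.

By \eqref{eq:Yfacts}, $\|f^{\rm nl}\|_{\cX}$ is continuous in $T'$, and it vanishes at $T'=0$. Assume that
\begin{equation}\label{eq:boot2}
\|f^{\rm nl}\|_{\cX}\le L^{-\frac12}\eps .
\end{equation}
We use \eqref{eq:Xfacts} for $f^{\rm nl}$, the linear energy estimate for $f^{\rm lin}$, and the $L^2$ energy inequality for \eqref{eq:2d} at frequencies $|\xi|<1$. On $[0,T']$ these give
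\begin{equation}\label{eq:Psi}
\|\Psi\|_{L^\infty_tH^{s_0}}+\nu^{\frac12}\|\nabla\Psi\|_{L^2_tH^{s_0}}\lesssim\eps .
\end{equation}
Now apply Lemma \ref{lem:circ} with $q=m+1$. By \eqref{eq:data}, $\cC$ and $Z$ are initially $O(\eps^2)$ in $H^q$. By \eqref{eq:F} and \eqref{eq:Psi}, their forcing is $O(\eps^2+\eps^3\nu^{-1/3})$ in $L^1_tH^q$. Hence
\begin{equation}\label{eq:mean}
\|\overline\Psi\|_{L^\infty_tH^{m+1}}\lesssim\eps^2 .
\end{equation}

Consider the quadratic terms in \eqref{eq:wave} with $l_3=0$. They vanish unless $l_2\ne0$. Their norm in $L^2(0,T';H^{s_0})$ is thus at most
\[
C\|\overline\Psi\|_{L^\infty_tH^1}\|\nabla\Psi\|_{L^2_tH^{s_0}}\lesssim\eps^3\nu^{-\frac12}.
\]
Combining this with \eqref{eq:F}, \eqref{eq:Yfacts}, \eqref{eq:cut} and Proposition \ref{prop:bil}, we find
\[
\|f^{\rm nl}\|_{\cX}\lesssim L^3\nu^{-\frac12}\eps^2+\nu^{-1}\eps^3+L^{\frac12}\nu^{-\frac13}\eps^2\lesssim L^{-1}\eps .
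\]
This improves \eqref{eq:boot2}. So \eqref{eq:Psi} and \eqref{eq:mean} hold on $[0,T]$.

\subsubsection{Dynamics of $u^1_0$}
It remains to bound $V$. The wave velocity is a time derivative up to small terms; a related integration by parts in time is used in \cite{CZ}. For a function $g$, let $\mathsf Ig=(\widetilde g,-\de_z^{-1}\de_y\widetilde g)$. This field is divergence free, and $\widetilde\bu=\mathsf Iu^2$. By \eqref{eq:2d},
\begin{equation}\label{eq:chi}
\bu=\de_t\chi+\overline u^3e_3-\mathcal H,\qquad\chi=\mathsf I\zeta,\qquad\mathcal H=\mathsf I(\nu\Delta\zeta-\bu\cdot\nabla\zeta+\cF^\zeta).
\end{equation}
By \eqref{eq:F}, \eqref{eq:Psi} and \eqref{eq:mean},
\[
\|\chi\|_{W^{m+1,\infty}}\lesssim\eps,\qquad\|\overline u^3e_3-\mathcal H\|_{W^{m,\infty}}\lesssim\eps^2+\nu\eps\ll\nu .
\]
For a divergence free field $\mathbf d$, let
\[
\mathsf T(\mathbf d;V',V)=\langle\mathbf d\cdot\nabla V',V\rangle_{H^m}+\langle\mathbf d\cdot\nabla V,V'\rangle_{H^m}.
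\]
Only commutators $[\de^\alpha,\mathbf d\cdot\nabla]$ with $1\le|\alpha|\le m$ contribute. Hence
\begin{align*}
|\mathsf T(\mathbf d;V,V)|&\lesssim\|\mathbf d\|_{W^{m,\infty}}\|\nabla V\|_{H^{m-1}}^2,\\
|\mathsf T(\mathbf d;V',V)|&\lesssim\|\mathbf d\|_{W^{m+1,\infty}}\|V'\|_{H^{m-1}}\|\nabla V\|_{H^m}.
\end{align*}
The second bound uses one integration by parts. From \eqref{eq:2d} and \eqref{eq:chi},
\begin{multline*}
\frac d{dt}\Big(\|V\|_{H^m}^2+\mathsf T(\chi;V,V)\Big)+2\nu\|\nabla V\|_{H^m}^2\\
=-\mathsf T(\overline u^3e_3-\mathcal H;V,V)+2\mathsf T(\chi;\de_tV,V)+2\langle\cF^V,V\rangle_{H^m}.
\end{multline*}
Also $\|\de_tV\|_{H^{m-1}}\lesssim(\nu+\eps)\|\nabla V\|_{H^m}+\|\cF\|_{H^m}$. Since $\eps^2\ll\nu$, the right-hand side is at most
\[
\nu\|\nabla V\|_{H^m}^2+C\|\cF\|_{H^m}^2+C\|\cF\|_{H^m}\|V\|_{H^m}.
\]
With \eqref{eq:F}, this gives the bound \eqref{eq:zero} for $V$, and hence for $u^1_0=V-\zeta$. \qed

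\section{Growth above the threshold -- proof of Theorem \ref{thm:growth}}
Let $\varphi=e^{-y^2/2}\cos z$, and take
\[
\psi_*=(0,\,-\de_z\varphi,\,\de_y\varphi,\,\beta\varphi).
\]
The solution does not depend on $x$. It solves \eqref{eq:2d} with $\cF=0$ and $V(0)=\zeta(0)=\eps\varphi$. This is the viscous $2d$ Boussinesq system with a passive scalar, so the solution is global and smooth. The norms $\|\Psi\|$ and $\|V\|$ do not increase.

Let $A=\kappa^c$ and $T=A\eps^{-2}$. Suppose, for a contradiction, that
\begin{equation}\label{eq:contra}
\|\psi(t)\|_{H^6}\le A\eps\qquad\text{on }[0,T].
\end{equation}
Write $a\lessapprox a'$ for $a\le CA^Ca'$, with $C$ independent of $c$. Note that $\nu T\le A/\kappa$ and $\eps\le1/\kappa$.

\subsection{The circulation}
At $t=0$, Taylor expansion along the isotherms gives, uniformly in $y$,
\[
\cC(0)=\overline{\zeta\de_yu^3+u^2\de_z\zeta}+O(\eps^3)=\overline{\zeta\varpi}+O(\eps^3)=\eps^2\,\mathcal U+O(\eps^3),
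\]
where
\[
\mathcal U(y)=\overline{\varphi\Delta\varphi}=\tfrac12(y^2-2)e^{-y^2}.
\]
The quantity $\overline{\zeta\varpi}$ is the pseudomomentum of the waves. Lemma \ref{lem:circ} with $q=3$ and \eqref{eq:contra} give, on $[0,T]$,
\begin{equation}\label{eq:C}
\|\overline\Psi\|_{H^3}\lessapprox\eps^2,\qquad\|\cC-\eps^2\mathcal U\|_{L^\infty}\lessapprox\eps^2/\kappa .
\end{equation}

\subsection{The waves leave}
Let $\fe(t)=\|\widetilde\Psi(t)\|_{W^{2,\infty}([0,2]\times\TT)}$. We claim that
\begin{equation}\label{eq:leave}
\int_0^T\fe^2\,dt\lessapprox\eps^{\frac13}.
\end{equation}
For $l\ne0$, $T_0\ge1$ and every $y$, we have the local smoothing bound
\[
\int_0^{T_0}\Big|\int e^{iy\eta+it\Lambda^\sigma}\widehat g(\eta)\,d\eta\Big|^2dt\lesssim T_0^{\frac12}\big\||\xi|^{\frac32}\widehat g\big\|_{L^2_\eta}^2 .
\]
For $|\eta|\le T_0^{-1/2}$ this follows from Cauchy--Schwarz. On each remaining half-line, take $\Lambda^\sigma$ as the variable of integration. Then apply Plancherel's theorem in $t$, using $|\de_\eta\Lambda^\sigma|\gtrsim T_0^{-1/2}|\xi|^{-3}$.

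Now consider a subinterval of $[0,T]$ of length at most $T_0$. By \eqref{eq:contra}, $\widetilde\Psi$ differs there from a linear inviscid solution by $\lessapprox T_0(\nu\eps+\eps^2)\lesssim T_0\eps^2$ in $H^4$. Since $H^4\subset W^{2,\infty}$ on the strip, the integral of $\fe^2$ over the subinterval is
\[
\lessapprox\eps^2T_0^{\frac12}+\eps^4T_0^3 .
\]
Take $T_0=\eps^{-2/3}$ and sum over $O(T/T_0)$ subintervals. This proves \eqref{eq:leave}.

\subsection{Shearing by the current}
Let $S=[\frac12,\frac32]\times\TT$. By the definitions of $\cC$ and $\mathcal H$, and by \eqref{eq:C}, on $S$ we have
\[
|\overline u^3-\cC|\lessapprox\fe^2+\eps^4,\qquad|\mathcal H|\lessapprox\nu\eps+\fe^2+\eps^4 .
\]
So \eqref{eq:chi}, \eqref{eq:C} and \eqref{eq:leave} give
\[
\bu=\de_t\chi+\eps^2\,\mathcal Ue_3+\bu^\flat,\qquad\int_0^T\|\bu^\flat\|_{L^\infty(S)}\,dt\lessapprox\kappa^{-\frac13}.
\]
Fix a nonzero function $0\le\rho\in C_c^\infty((\frac12,\frac32))$, and let
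\[
\Xi(t,y,z)=\rho(y)\cos\big(z-\eps^2t\,\mathcal U(y)\big).
\]
Then $(\de_t+\eps^2\mathcal U\de_z)\Xi=0$. On $[0,T]$ we have $\|\Xi\|_{W^{2,\infty}}\lessapprox1$ and $|\nabla\de_t\Xi|\lessapprox\eps^2$. Since $\cD V=0$,
\[
\frac d{dt}\Big(\langle V,\Xi\rangle-\langle V,\chi\cdot\nabla\Xi\rangle\Big)=\langle V,\bu^\flat\cdot\nabla\Xi+\nu\Delta\Xi-\chi\cdot\nabla\de_t\Xi\rangle-\langle\de_tV,\chi\cdot\nabla\Xi\rangle .
\]
On $S$ we have $|V|\lessapprox\eps$, $|\chi|\lesssim\fe\lessapprox\eps$ and $|\de_tV|\lessapprox\nu\eps+\eps(\fe+\eps^2)$. Integrating over $[0,T]$ and using \eqref{eq:leave}, we obtain
\[
\big|\langle V,\Xi\rangle(T)-\langle V,\Xi\rangle(0)\big|\lessapprox\eps\kappa^{-\frac13}.
\]
But $\langle V,\Xi\rangle(0)$ is a fixed positive multiple of $\eps$. So $\langle V,\Xi\rangle(T)\gtrsim\eps$, provided that $c$ is small and $\kappa$ is large.

On the other hand, $\mathcal U'=y(3-y^2)e^{-y^2}$ does not vanish on $[\frac12,\frac32]$, and $\eps^2T=A$. Two integrations by parts in $y$, together with \eqref{eq:contra}, give
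\[
|\langle V,\Xi\rangle(T)|\lesssim A^{-2}\|V(T)\|_{H^2}\lesssim\eps/A .
\]
For large $\kappa$ these two bounds contradict each other. This proves \eqref{eq:growth}.

Finally, let $\eps=\nu^\gamma$ with $0<\gamma<\frac12$. Then $\kappa=\nu^{-\min\{1-2\gamma,\gamma\}}$. Interpolating \eqref{eq:growth} with $\|\psi\|\lesssim\eps$ gives
\[
\sup_t\|\psi\|_{H^m}\gtrsim_m\eps\kappa^{cm/6}\qquad\text{for }m\ge6 .
\]
For $m$ large, the right-hand side tends to infinity as $\nu\to0$. \qed

\end{document}
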